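\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{convention}[definition]{Convention}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Conf}{Conf}

\title[Picard groups of Hurwitz spaces]{Picard groups of the Hurwitz spaces of simply branched covers}
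\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 14H10. Secondary: 14C22, 30F30, 20F36}
\keywords{Hurwitz spaces, Picard rank conjecture, meromorphic differentials, translation surfaces, arc complexes}

\begin{document}

\begin{abstract}
We prove the Picard rank conjecture: the Hurwitz space of simply branched covers of the projective line of degree $d$ and genus $g$ has trivial rational Picard group. This was known for $d\leq 5$, for $d\geq g$, and for $g$ sufficiently large in terms of $d$.

We view a cover as a translation surface with poles, and push its zeroes into the poles. For $d\geq 6$, we show that these degenerations detect all of the second cohomology until the genus has dropped to three or four. In these genera the Picard group is computed by the Riemann--Roch theorem. The proof allows arbitrary ramification over one point.
\end{abstract}

\maketitle
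\setcounter{tocdepth}{1}
\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

A nonconstant meromorphic function $f$ on a compact Riemann surface is a branched cover of the sphere. Through the differential $df$, it is also a flat surface of infinite area. The moduli spaces of such functions, the Hurwitz spaces, have been used to study algebraic curves since Clebsch and Hurwitz. They are finite covers of configuration spaces, but the degree of the cover is very large, and their topology is hard to read from this description.

Denote by $\cH_{d,g}$ the moduli space of connected, simply branched covers $X\to\PP^1$ of degree $d$ and genus $g$ over $\CC$, up to automorphisms of the target. The \emph{Picard rank conjecture} asserts that $\Pic(\cH_{d,g})\otimes\QQ=0$; see Diaz and Edidin \cite{DE}, and Harris and Morrison \cite{HM}. It is the counterpart for Hurwitz spaces of Harer's theorem on the Picard group of $\cM_g$.

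When $d>2g-2$, the conjecture reduces to Harer's theorem by Riemann--Roch (see Mochizuki \cite{Mo}). Mullane \cite{Mu} extended this range to $d\geq g$ by working with strata of exact differentials. Deopurkar and Patel \cite{DP} proved the conjecture for $d\leq 5$, where structure theorems for covers are available. More recently, Landesman and Levy \cite{LL} computed the stable homology of Hurwitz spaces, and deduced the conjecture for $g$ sufficiently large in terms of $d$. To our knowledge, there was no degree $d\geq 6$ for which it was known in all genera. The purpose of this paper is to prove it in general.

\begin{theorem}\label{MT1}
For all $d\geq 2$ and $g\geq 0$, we have $\Pic(\cH_{d,g})\otimes\QQ=0$.
\end{theorem}

Equivalently, the rational Picard group of the normalized space of admissible covers is spanned by boundary divisors. Our proof treats all $d\geq 6$, and we quote \cite{DP} for $d\leq 5$. For instance, the first case covered by neither \cite{DP} nor \cite{Mu} is $\cH_{6,7}$.

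The proof is an induction in which the orders of the poles change, so we need a more general statement. Let $\sigma\in S_d$ be a permutation with $n$ cycles, fixed points included. We denote by $\cH(\sigma,b)$ the space of connected covers of $\PP^1$ with numbered sheets, monodromy $\sigma$ at infinity, and $b$ further branch points, all simple (see Section~\ref{sec:flat}). The genus $g$ of these covers is given by
\begin{equation}\label{eq:RH}
b=2g-2+d+n.
\end{equation}

\begin{theorem}\label{MT2}
Let $d\geq 6$ and $\sigma\in S_d$, and assume that $g\geq 3$. Then:
\begin{enumerate}
\item $H^1(\cH(\sigma,b),\QQ)$ has dimension one;
\item $\Pic(\cH(\sigma,b))$ is finite.
\end{enumerate}
\end{theorem}

The bound on the genus does not depend on $d$. It is sharp for the first statement (Remark~\ref{rk:genus2}).

The plan of the proof resembles that of Boissy's classification of the connected components of strata of meromorphic differentials \cite{Bo}. He cuts a translation surface with poles into infinite zippered rectangles, and observes that their parameters satisfy no suspension condition. One can therefore degenerate the surface one parameter at a time. This shows that every component comes from a smaller stratum, and the induction ends in low genus, where Abel's theorem gives the answer. That argument concerns $H_0$. Ours concerns $H_1$ and $H_2$ in the case of exact differentials, with Riemann--Roch in place of Abel's theorem.

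To reach $H_2$, one has to organize the possible degenerations into a simplicial complex, and here we use methods from homological stability. Complexes of arcs were applied to Hurwitz spaces by Ellenberg, Venkatesh and Westerland \cite{EVW}. We keep only the arcs along which the cover can be cut without being disconnected, as Harer \cite{Ha} did for mapping class groups. The connectivity of this subcomplex has a lower bound that is independent of the degree. We then never need to compute $H^2$, or to prove that it stabilizes. It is enough that $H^2$ is detected on the smaller spaces, since algebraic classes restrict to algebraic classes.

The paper is organized as follows.
\begin{itemize}
\item Section~\ref{sec:flat} gives the flat, combinatorial and algebraic descriptions of $\cH(\sigma,b)$.
\item Section~\ref{sec:tools} contains three tools: pushing a zero into a pole, colliding two critical values, and the complex of nonseparating arcs.
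\item Section~\ref{sec:low} treats the initial cases, which have genus at most four.
\item Section~\ref{sec:hom} shows that, in higher genus, $H_1$ and $H_2$ come from spaces with fewer zeroes.
\item Section~\ref{sec:pic} deduces the two theorems.
\end{itemize}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Flat structures defined by exact differentials}\label{sec:flat}

\begin{convention}
Unless otherwise stated, $d\geq 6$, and homology and cohomology have rational coefficients. Line bundles are algebraic. Moduli spaces are regarded as stacks, which does not affect rational cohomology or rational Picard groups.
\end{convention}

\subsection{Zippered planes}\label{sec:zip}
Let $f$ be a meromorphic function of degree $d$ on a compact connected Riemann surface $X$ of genus $g$, with poles $p_1,\dots,p_n$ of orders $\mu_1,\dots,\mu_n$. We call $f$ \emph{simple} if the zeroes of $df$ are simple and $f$ takes distinct values at them. The number $b$ of these zeroes is given by \eqref{eq:RH}. By a critical value we always mean a finite one.

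Assume that the critical values have distinct real parts, and remove from $\CC$ the upward vertical half-line starting at each of them. The preimage of what remains consists of $d$ slit planes. One recovers $(X,df)$ by zipping them: along each half-line, two planes are glued crosswise and every other plane is glued to itself. This classical picture is the infinite zippered rectangle construction of \cite[Section~3.3]{Bo} for an exact differential, with the rectangles grouped into planes. A cell decomposition of this kind was already used by Diaz and Edidin \cite{DE} in their approach to the conjecture.

The imaginary parts of the critical values are unconstrained. So any set of zeroes can be pushed up their half-lines into the poles, which undoes the corresponding crosswise gluings. If the limit is connected, it is again a simple function of degree $d$, with fewer zeroes and possibly other pole orders.

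\subsection{Moduli space}\label{sec:moduli}
A \emph{numbering} of $f$ is a numbering of its $d$ sheets over the far end of the positive imaginary axis. It turns the monodromy along a large circle into a permutation $\sigma\in S_d$, with cycles of lengths $\mu_1,\dots,\mu_n$. We denote by $\cH(\sigma,b)$ the space of numbered simple functions with this monodromy and with $b$ critical values.

Let $\Conf_b$ be the space of subsets of $\CC$ with $b$ elements. It is aspherical, and its fundamental group is the braid group $B_b$. By the Riemann existence theorem, $\cH(\sigma,b)$ is a finite \'etale cover of $\Conf_b$, and in particular a smooth affine variety of dimension $b$. Its fiber is the set $T(\sigma,b)$ of tuples $x=(x_1,\dots,x_b)$ of transpositions that satisfy $x_1\cdots x_b=\sigma$ and are \emph{transitive}, that is, generate a transitive subgroup. The generators of $B_b$ act by the Hurwitz moves
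\[
(x_i,x_{i+1})\mapsto(x_ix_{i+1}x_i^{-1},x_i).
\]

We often replace $\CC$ by a large closed disk $\DD$, with a base point $*$ at its top. The half-lines become $b$ disjoint \emph{standard arcs} from $*$ to the critical values, ordered from left to right, and $x_i$ is the monodromy around the $i$-th arc.

The following theorem goes back to Clebsch and Hurwitz; see Kluitmann \cite{Kl} for arbitrary $\sigma$.

\begin{theorem}\label{th:clebsch}
Let $d\geq 2$, and let $\sigma\in S_d$ have $n$ cycles. The set $T(\sigma,b)$ is nonempty if and only if \eqref{eq:RH} holds for an integer $g\geq 0$. In this case $B_b$ acts transitively on it.
\end{theorem}

Hence $\cH(\sigma,b)$ is a $K(\Gamma,1)$, where $\Gamma\subset B_b$ is the stabilizer of a tuple. The exponent sum $B_b\to\ZZ$ induces a map
\[
e\colon H_1(\cH(\sigma,b))\to\QQ.
\]
It is the winding number of the discriminant of the critical values. It is onto for $b\geq 2$, since $\Gamma$ has finite index.

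A \emph{word} is a sequence $w=(\tau_1,\dots,\tau_k)$ of transpositions. We set
\[
\sigma_w=\tau_k\cdots\tau_1\sigma,\qquad \cH_w=\cH(\sigma_w,b-k),
\]
and we denote by $g(w)$ the genus that \eqref{eq:RH} assigns to $(\sigma_w,b-k)$. Multiplication by a transposition \emph{merges} two cycles if the points that it exchanges lie in different cycles, and \emph{splits} a cycle otherwise. By \eqref{eq:RH},
\begin{equation}\label{eq:gw}
g(w)=g-\#\{i:\ \tau_i\text{ splits a cycle of }\tau_{i-1}\cdots\tau_1\sigma\}\ \geq\ g-k.
\end{equation}
By Theorem~\ref{th:clebsch}, we have $g(w)\geq 0$ if and only if $T(\sigma,b)$ contains a tuple $(w,y)$ with $y$ transitive.

\subsection{Algebraic description}\label{sec:alg}
Fix $\sigma$ and $g$, and write $D=\sum\mu_ip_i$. Let $\cG$ be the moduli space of $(X,p_1,\dots,p_n,f)$, where $X$ is smooth of genus $g$ and $f$ is any function with polar divisor $D$. The coefficient of order $-\mu_i$ at $p_i$ is a linear map
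\[
\ell_i\colon H^0(X,\mathcal O(D))\to (T_{p_i}X)^{\otimes\mu_i},
\]
and $f$ has polar divisor $D$ exactly when no $\ell_i(f)$ vanishes.

Let $\cF\to\cG$ be the \'etale Galois cover, with group $\prod\ZZ/\mu_i\ZZ$, obtained by choosing vectors $u_i\in T_{p_i}X$ with $u_i^{\otimes\mu_i}=\ell_i(f)$. The vector $u_i$ determines a $\mu_i$-th root of $f$ near $p_i$, hence singles out one of the sheets at $p_i$. Once the cycles of $\sigma$ are ordered and an element is chosen in each, the $u_i$ are equivalent to a numbering with monodromy $\sigma$. Thus $\cH(\sigma,b)$ is the open subset of $\cF$ where $f$ is simple.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Tools}\label{sec:tools}

From now on we write $\cH=\cH(\sigma,b)$ and $\Gamma=\pi_1(\cH)$.

\subsection{Pushing a zero into a pole}
Let $\tau$ be a transposition with $g(\tau)\geq 0$, and choose a tuple $x=(\tau,y)\in T(\sigma,b)$ with $y$ transitive. For $Q\in\Conf_{b-1}$, put $R(Q)=1+\max_{q\in Q}|q|$. The map $Q\mapsto Q\cup\{-R(Q)\}$ induces the inclusion $B_{b-1}\subset B_b$ on the last $b-1$ strands, which sends the stabilizer of $y$ into that of $x$. So it lifts to a continuous map
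\[
j_\tau\colon\cH_\tau\to\cH.
\]
This map is not holomorphic, but it preserves algebraic classes.

\begin{lemma}\label{lem:push}
For every line bundle $L$ on $\cH$, there is a line bundle $L'$ on $\cH_\tau$ such that $j_\tau^*c_1(L)=c_1(L')$.
\end{lemma}

\begin{proof}
Let $\overline U=\{(Q,z)\in\Conf_{b-1}\times\PP^1:\ z\notin Q\}$. Let $U\subset\overline U$ be the complement of the smooth divisor $\{z=\infty\}\cong\Conf_{b-1}$. Pulling back $\cH$ by $(Q,z)\mapsto Q\cup\{z\}$, we get a finite \'etale cover $V\to U$ and a morphism $V\to\cH$.

Let $\overline V$ be the normalization of $\overline U$ in $V$. Over a neighborhood of a point of the divisor, it is a disjoint union of covers of the form $(Q,v)\mapsto(Q,v^{-m})$. Hence $\overline V$ is smooth, and the reduced divisor $V_\infty=\overline V\setminus V$ is finite \'etale over $\Conf_{b-1}$. In particular the pullback of $L$ to $V$ extends to a line bundle $\overline L$ on $\overline V$.

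The map $j_\tau$ factors through a map $\cH_\tau\to V$ that lies over $Q\mapsto(Q,-R(Q))$. Now push the new zero vertically, by lifting the homotopy
\[
Q\mapsto(Q,-R(Q)+it),\qquad 0\leq t<\infty.
\]
By the local model, the lift extends continuously to $t=\infty$, where it gives a map $j_\infty\colon\cH_\tau\to V_\infty$ over $\Conf_{b-1}$. A continuous map between finite \'etale covers of a variety, commuting with the projections, is a morphism. So we can take $L'=j_\infty^*\overline L$.
\end{proof}

\subsection{Colliding two critical values}\label{sec:collide}
We say that a permutation has \emph{type $3$} if it is a $3$-cycle, and \emph{type $2$} if it is a product of two disjoint transpositions. These are the monodromies that appear when two critical values collide while the surface stays smooth.

For $\nu\in\{2,3\}$, let $T_\nu$ be the set of transitive tuples $(\rho,y_1,\dots,y_{b-2})$ with product $\sigma$, where $\rho$ has type $\nu$ and the $y_i$ are transpositions. The braids that do not permute the first strand with the others act on $T_\nu$. They include the Hurwitz moves on $y$, the full twist of the first two entries
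\begin{equation}\label{eq:twist}
(\rho,t)\mapsto(t'\rho t',t'),\qquad t'=\rho t\rho^{-1},
\end{equation}
and its inverse, which replaces $\rho$ by $t\rho t$. The next lemma belongs to the theory of covers with two special fibers (see Wajnryb \cite{Wa}). We include a proof in the form that we need.

\begin{lemma}\label{lem:collide}
If $g\geq 2$, then each of $T_2$ and $T_3$ is a single orbit.
\end{lemma}

\begin{proof}
\emph{Step 1: every orbit contains a tuple $(\rho,y)$ with $y$ transitive.}
Call \emph{blocks} the orbits in $\{1,\dots,d\}$ of the group generated by $y$. In the given orbit, choose a tuple that minimizes the number of blocks, and then the number of entries of $y$ supported in blocks of size two. Suppose that there are several blocks.

The blocks correspond to the components of the cover of the disk defined by $y$. Writing $\rho$ as a product of two transpositions, we obtain a connected surface of genus $g$ by attaching two bands to this cover. A band raises the total genus by at most one, and does not raise it if it joins two components. So the total genus of the blocks is at least $g-1$, and some block $B$ has positive genus. In particular $|B|\geq 2$.

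Let $t$ be any transposition supported in $B$. By Theorem~\ref{th:clebsch} and \eqref{eq:gw}, applied in $B$, Hurwitz moves bring $y$ to the form $(t,y')$, where $y'$ has the same blocks as $y$. The move \eqref{eq:twist} then replaces $t$ by $\rho t\rho^{-1}$. If $\rho(B)$ meets two blocks, a suitable choice of $t$ lowers the number of blocks, which is impossible.

So $\rho(B)$ lies in one block $B'$, and $B'\neq B$ by transitivity. As $\rho$ moves at most four points, we get $|B|=2$, and the support of $\rho$ is $B\cup\rho(B)$. By transitivity again there is no other block, so $|B'|=d-2>2$. The move \eqref{eq:twist} now keeps the blocks and transfers an entry from $B$ to $B'$. This also contradicts our choice.

\smallskip
\emph{Step 2: the orbit does not depend on $\rho$.}
Let $\rho$ have type $\nu$, and let $g_\rho$ be the genus of $(\rho^{-1}\sigma,b-2)$. By \eqref{eq:gw}, $g_\rho\geq 0$. By Theorem~\ref{th:clebsch}, tuples $(\rho,y)$ with $y$ transitive exist and lie in one orbit $O(\rho)$. If $g_\rho\geq 1$, then for any transposition $t$ we can take $y=(t,y')$ with $y'$ transitive. The inverse of \eqref{eq:twist} then gives
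\begin{equation}\label{eq:conj}
O(\rho)=O(t\rho t)\qquad\text{for every transposition } t.
\end{equation}

Every possible support carries some $\rho$ with $g_\rho\geq 1$. Indeed, it suffices to find $\rho=\tau_1\tau_2$ such that one of the two letters merges. If the support meets two cycles of $\sigma$, choose $\tau_1$ joining them. If it consists of three points $i,j,k$ of one cycle, take $\tau_1=(i\,j)$, which separates $i$ from $j$. Then one of $(i\,k)$ and $(j\,k)$ merges. If it consists of four points $i,j,k,l$ of one cycle, in this cyclic order, take $\tau_1=(i\,k)$ and $\tau_2=(j\,l)$.

Two distinct permutations of type $\nu$ with the same support are conjugate by a transposition. So, by \eqref{eq:conj}, $O(\rho)$ depends only on the support of $\rho$, and does not change when a transposition is applied to this support. Hence it is constant.
\end{proof}

An \emph{interval} is an embedded path in the interior of $\DD$ that joins two critical values and avoids the others. A braid carries it to the standard interval between the first two critical values. We say that it has type $\nu$ if $x_1x_2$ then has type $\nu$. In this case the half-twist $h$ along the interval permutes cyclically the $\nu$ factorizations of $x_1x_2$ into two transpositions, and $h^\nu\in\Gamma$.

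The moves on $T_\nu$ are induced by braids of $B_b$ that preserve the standard interval. So Lemma~\ref{lem:collide} shows that, for $g\geq 2$, the isotopy classes of intervals of type $\nu$ form exactly one $\Gamma$-orbit. We obtain two well defined classes
\[
m_\nu=[h^\nu]\in H_1(\cH),\qquad e(m_\nu)=\nu\qquad(\nu=2,3).
\]

\subsection{The complex of nonseparating arcs}\label{sec:arcs}
We now describe all the ways of pushing zeroes into the poles without disconnecting the surface.

Let $P$ be a set of $b$ interior points of $\DD$, and let $\Delta\subset\partial\DD$ be finite and nonempty. An \emph{arc} is an embedded path from a point of $\Delta$ to a point of $P$ whose interior avoids $P\cup\partial\DD$, taken up to isotopy. Let $A$ be the simplicial complex whose simplices are the systems of distinct arcs that are disjoint outside $\Delta$. In particular, the arcs of a simplex end at distinct points of $P$. Hatcher and Wahl proved that $A$ is $(b-2)$-connected \cite[Proposition~7.2]{HW}.

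Cutting $\DD$ along a system $\alpha$ of $k$ arcs gives a disk $\DD_\alpha$ with $b-k$ interior marked points. The link of $\alpha$ is the complex of the same kind for $\DD_\alpha$, where arcs may start from any copy of a point of $\Delta$.

Let $S\to\DD$ be a cover of degree $d$, possibly disconnected, with simple branching over each point of $P$ and no other branching. If it has $c(S)$ components, its first Betti number is
\[
r(S)=b-d+c(S)\leq b.
\]
Denote by $S_\alpha$ the induced cover of $\DD_\alpha$.

\begin{definition}
A system $\alpha$ is \emph{nonseparating} if $c(S_\alpha)=c(S)$. These systems form a subcomplex $Y(S)$ of $A$.
\end{definition}

The proof of the next proposition is a link argument in the manner of \cite{Ha,HV}. As usual, the empty complex has $\widetilde H_{-1}=\QQ$.

\begin{proposition}\label{prop:arcs}
We have $\widetilde H_i(Y(S))=0$ for $i\leq r(S)-2$.
\end{proposition}

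\begin{proof}
We use induction on $b$, for all $\Delta$ and $S$. If $b=0$ there is nothing to prove. Write $r=r(S)$.

Up to homeomorphism, $S$ is obtained from $S_\gamma$ by attaching one band for each arc of the system $\gamma$. Let $G_\gamma$ be the graph whose vertices are the components of $S_\gamma$ and whose edges are these bands. Removing an arc from $\gamma$ contracts the corresponding edge, or erases it if it is a loop. The system $\gamma$ is nonseparating exactly when all the edges are loops.

Let $A_k\subset A$ consist of the systems $\gamma$ such that at most $k$ edges of $G_\gamma$ are not loops. Loops remain loops under contraction, so this is a finite filtration of $A$ by subcomplexes, with $A_0=Y(S)$.

Let $k\geq 1$. A simplex of $A_k$ that is not in $A_{k-1}$ is written uniquely as $\alpha\cup\beta$, where $\alpha$ has $k$ arcs, $G_\alpha$ has no loop, and $\beta$ is a possibly empty simplex of $Y(S_\alpha)$. Removing an arc of $\beta$ preserves this form, and removing an arc of $\alpha$ gives a simplex of $A_{k-1}$. Therefore
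\[
H_i(A_k,A_{k-1})=\bigoplus_\alpha\widetilde H_{i-k}(Y(S_\alpha)).
\]
For each such $\alpha$ we have $c(S_\alpha)\geq c(S)+1$, hence $r(S_\alpha)\geq r-k+1$. By induction, the right-hand side vanishes for $i\leq r-1$.

It follows that $H_i(A,Y(S))=0$ for $i\leq r-1$. So, for $i\leq r-2\leq b-2$, we get $\widetilde H_i(Y(S))=\widetilde H_i(A)=0$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Low genus case}\label{sec:low}

\subsection{Classes coming from the moduli space of curves}
Let $\lambda$ be the Hodge class and $\psi_1,\dots,\psi_n$ the cotangent classes on $\cM_{g,n}$. We use the following known facts.
\begin{enumerate}
\item[(a)] The classes $\lambda,\psi_1,\dots,\psi_n$ span $\Pic(\cM_{g,n})\otimes\QQ$. For $g\geq 2$, we have $H^1(\cM_{g,n})=0$, and the $\psi_i$ are independent in $H^2(\cM_{g,n})$. For $g\geq 3$, so are $\lambda,\psi_1,\dots,\psi_n$. These results are due to Harer, and to Arbarello and Cornalba; see \cite{AC1,AC2}.
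\item[(b)] Let $a_i\geq 0$ with $\sum a_i\geq g$. On a general pointed curve, $\sum a_ip_i$ is nonspecial. This holds because a general point is not a ramification point of a given linear series.
\item[(c)] Let $g\geq2$ and $a_i\geq 0$ with $\sum a_i=2g-2$. The locus where $\sum a_ip_i$ is canonical has codimension $g-1$ in $\cM_{g,n}$. This is the dimension formula for strata of Abelian differentials (see \cite{KZ}).
\end{enumerate}

Also, let $V$ be smooth and connected, and let $Z\subsetneq V$ be a closed subvariety with $s$ components of codimension one. Then there is an exact sequence
\begin{equation}\label{eq:gysin}
0\to H^1(V)\to H^1(V\setminus Z)\to\QQ^s\to H^2(V)\to H^2(V\setminus Z).
\end{equation}
The map to $\QQ^s$ is evaluation on the meridians of these components, and the next map sends the basis vectors to their classes.

The following lemma is well known (see for instance \cite{KKZ}), and holds in every genus.

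\begin{lemma}\label{lem:taut}
The classes $\lambda$ and $\psi_i$ vanish in $\Pic(\cH)\otimes\QQ$.
\end{lemma}

\begin{proof}
The vector $u_i$ trivializes $\psi_i$. Let $\pi$ be the universal curve over $\cH$, and let $\omega$ be its relative canonical bundle. The section $df$ of $\omega$ has divisor $N-\sum(\mu_i+1)P_i$, where $N$ is the locus of zeroes and $P_i$ is the $i$-th pole. The bundle $\omega$ is trivial on $P_i$, and the second derivative of $f$ trivializes $\omega^{\otimes 2}$ on $N$. By Mumford's formula, $12\lambda=\pi_*(c_1(\omega)^2)=0$ in $\Pic(\cH)\otimes\QQ$.
\end{proof}

\subsection{Picard groups}

\begin{proposition}\label{prop:lowpic}
We have $\Pic(\cH)\otimes\QQ=0$ in each of the following cases:
\begin{enumerate}
\item $g\leq 2$ and $\sigma$ is the identity;
\item $g=3$;
\item $g=4$ and $n=1$.
\end{enumerate}
\end{proposition}

\begin{proof}
By (a) and Lemma~\ref{lem:taut}, it is enough to show that $\Pic(\cH)\otimes\QQ$ is spanned by pullbacks from $\cM_{g,n}$. Over the locus where $D$ is nonspecial, the spaces $H^0(X,\mathcal O(D))$ form a vector bundle $E$ of rank $d-g+1$. In case (1), $D$ is always nonspecial and $\cH$ is open in $E$, so we are done.

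In the other cases, let $\cM^\circ\subset\cM_{g,n}$ be the open set where $D$ and all the divisors $D-p_i-p_j$, $i\neq j$, are nonspecial. For degree reasons it is all of $\cM_{g,n}$ when $d\geq 7$. For $d=6$, the part of $\cH$ that does not lie over $\cM^\circ$ has codimension at least two:
\begin{itemize}
\item If $g=3$, some $D-p_i-p_j$ must be canonical. By (c) this has codimension two, and $h^0(D)$ does not jump.
\item If $g=4$ and $n=1$, then $D$ must be canonical. This has codimension three, and $h^0(D)$ jumps by one.
\end{itemize}
So it suffices to prove that every divisor class on the preimage $\cF^\circ\subset\cF$ of $\cM^\circ$ is a pullback.

The morphism $\cF^\circ\to\cM^\circ$ is smooth. A nonempty fiber is a cover of the complement of the hyperplanes $\ker\ell_i$, which are distinct by the definition of $\cM^\circ$. A meridian of $\ker\ell_i$ acts as a generator of the factor $\ZZ/\mu_i\ZZ$, so this cover is connected. The nonempty fibers are therefore irreducible. Hence a prime divisor of $\cF^\circ$ that does not dominate $\cM^\circ$ is the pullback of a divisor. We may thus replace $\cM^\circ$ by any nonempty open subset $\cM'$.

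Let $I=\{i:\mu_i\geq 2\}$. The effective divisor $D-\sum_{i\in I}p_i$ has degree at least $d/2\geq 3$ in case (2), and degree $d-1\geq 5$ in case (3). By (b), the forms $\ell_i$, $i\in I$, are independent on a general pointed curve. Choose for $\cM'$ a variety over which the tangent lines at the $p_i$ are trivial and these forms are part of a system of linear coordinates on $E$. Replacing the coordinate $\ell_i$ by $u_i$ for $i\in I$ identifies the preimage of $\cM'$ in $\cF$ with an open subset of $\cM'\times\CC^{d-g+1}$. Every divisor class on such a subset is a pullback.
\end{proof}

\subsection{First homology}

\begin{proposition}\label{prop:lowH1}
If $g=2$, then $H_1(\cH)$ is spanned by $m_2$ and $m_3$. If $g=3$, then $e\colon H_1(\cH)\to\QQ$ is an isomorphism.
\end{proposition}

\begin{proof}
We compute $H^1$ successively for $\cG$, $\cF$ and $\cH$.

Since $d\geq 2g$, the bundle $E$ is defined over all of $\cM_{g,n}$, and each $\ell_i$ is onto on every fiber. So $\cG$ is the complement in $E$ of $n$ distinct subbundles of corank one, with classes $-\mu_i\psi_i$. By (a) and \eqref{eq:gysin}, $H^1(\cG)=0$. In the same way, if $g=3$ then $\lambda\neq 0$ in $H^2(\cG)$, hence also in $H^2(\cF)$ by transfer.

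Next, $H^1(\cF,\CC)$ is the sum of the groups $H^1(\cG,\CC_\chi)$, where $\chi$ runs over the characters of $\prod\ZZ/\mu_i\ZZ$ and $\CC_\chi$ is the associated local system. Let $\chi$ be nontrivial, and let $F$ be a general fiber of $\cG\to\cM_{g,n}$. As $d-3\geq g$, fact (b) shows that any set of at most three of the forms $\ell_i$ is independent. It follows that $\pi_1(F)=\ZZ^n$, with the meridians as a basis. This is clear for $n\leq 3$. For $n>3$ it is Zariski's theorem, since a general plane section of the projectivized arrangement is a union of lines with only double points.

The character $\chi$ is nontrivial on this abelian group, so
\[
H^0(F,\CC_\chi)=H^1(F,\CC_\chi)=0.
\]
Over a dense Zariski open subset of $\cM_{g,n}$, the space $\cG$ is a topological fiber bundle with fiber $F$. By the Leray spectral sequence, $H^1(\,\cdot\,,\CC_\chi)$ vanishes on this part of $\cG$. Restriction to a dense Zariski open subset is injective on $H^1$, so $H^1(\cG,\CC_\chi)=0$. We conclude that $H^1(\cF)=0$.

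The space $\cF$ is smooth of dimension $b$, and the map that sends $f$ to its branch divisor in $\CC$ has finite fibers. So, outside codimension two, a point of $\cF\setminus\cH$ has one double critical value, with monodromy of type $2$ or $3$, and $b-2$ simple ones. The points of type $\nu$ are parametrized by a finite cover of a configuration space with fiber $T_\nu$. By Lemma~\ref{lem:collide} this cover is connected. Hence $\cF\setminus\cH$ has exactly two components $Z_2,Z_3$ of codimension one, and \eqref{eq:gysin} becomes
\begin{equation}\label{eq:Z}
0\to H^1(\cH)\to\QQ Z_2\oplus\QQ Z_3\to H^2(\cF)\to H^2(\cH).
\end{equation}
A meridian of $Z_\nu$ is a power of a half-twist along an interval of type $\nu$. So $m_2$ and $m_3$ span $H_1(\cH)$.

If $g=3$, then by Lemma~\ref{lem:taut} the class $\lambda$ is a nonzero element of the kernel of the last map. So $\dim H^1(\cH)\leq 1$, and the surjection $e$ is an isomorphism.
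\end{proof}

\begin{remark}\label{rk:genus2}
In genus two, $\lambda$ is torsion on $\cM_{2,n}$, so $\Pic(\cG)\otimes\QQ=0$. The divisors $Z_2$ and $Z_3$ are pulled back from $\cG$, and \eqref{eq:Z} gives $\dim H^1(\cH)=2$.
\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Higher genus case: homology}\label{sec:hom}

Assume that $g\geq 4$. Fix a tuple in $T(\sigma,b)$, with stabilizer $\Gamma$, and let $S\to\DD$ be the corresponding cover. We view $B_b$ as the mapping class group of $\DD$ with $b$ marked points. Then $\Gamma$ acts on the complex $Y=Y(S)$ defined with $\Delta=\{*\}$. Note that
\[
r(S)=b-d+1=2g+n-1\geq 8.
\]

Each arc has a \emph{label}: the monodromy of the loop that follows the arc, turns around its endpoint and comes back. The arcs of a simplex are ordered from left to right at $*$, so a simplex with $k$ arcs determines a word of length $k$. This word is $\Gamma$-invariant, and passing to a face deletes letters.

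The group $B_b$ acts transitively on the systems of $k$ arcs, and the stabilizer of the first $k$ standard arcs is the group $B_{b-k}$ of braids on the remaining strands. So the $\Gamma$-orbits of simplices of $Y$ with word $w$ correspond to the $B_{b-k}$-orbits of tuples $(w,y)$ with $y\in T(\sigma_w,b-k)$. By Theorem~\ref{th:clebsch}, there is one such orbit if $g(w)\geq 0$, and none otherwise. The stabilizer of a simplex in this orbit is $\pi_1(\cH_w)$, and it fixes the simplex pointwise.

Consider the spectral sequence for the homology of $\Gamma$ with coefficients in the augmented chain complex of $Y$ (see \cite[Chapter~VII]{Br}). We index its columns by the number $k\geq 0$ of arcs:
\[
E^1_{k,q}=\bigoplus_{|w|=k,\ g(w)\geq 0}H_q(\cH_w),\qquad
d^s\colon E^s_{k,q}\to E^s_{k-s,q+s-1}.
\]
Here $E^1_{0,q}=H_q(\cH)$. The differential $d^1$ is the alternating sum of the maps induced by including the stabilizer of a simplex in those of its faces. On $E^1_{1,q}$ it is the sum of the maps $(j_\tau)_*$. We use three properties.

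\begin{enumerate}
\item[(i)] We have $E^\infty_{k,q}=0$ for $k+q\leq r(S)-1$, by Proposition~\ref{prop:arcs}.
\item[(ii)] We have $E^2_{k,0}=0$ for $k\leq 3$. Indeed, by \eqref{eq:gw}, all words of length at most four occur. In these degrees, the row $q=0$ is therefore the complex of all words, with the alternating sum of the deletions as differential. Adding a fixed letter at the beginning of a word is a contracting homotopy of that complex.
\item[(iii)] The maps $e$ define a surjective chain map $E^1_{\bullet,1}\to E^1_{\bullet,0}$, because they are all restrictions of the exponent sum of $B_b$. Its kernel is a complex $K_\bullet$, with
\[
K_k=\bigoplus_{|w|=k}K_w,\qquad K_w=\ker\bigl(e\colon H_1(\cH_w)\to\QQ\bigr).
\]
\end{enumerate}

\begin{proposition}\label{prop:H1}
For every $\sigma$ and every $g\geq 3$, the map $e\colon H_1(\cH)\to\QQ$ is an isomorphism.
\end{proposition}

\begin{proof}
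We use induction on $b$. The case $g=3$ is Proposition~\ref{prop:lowH1}, so let $g\geq 4$. By (i), $E^\infty_{0,1}=0$, and by (ii), $E^2_{2,0}=0$. Hence $d^1\colon E^1_{1,1}\to H_1(\cH)$ is onto.

Words of length one have genus at least three, so $K_1=0$ by induction. By (iii) and (ii),
\[
E^1_{1,1}/d^1E^1_{2,1}\ \cong\ E^1_{1,0}/d^1E^1_{2,0}\ \cong\ \QQ.
\]
Thus $\dim H_1(\cH)\leq 1$, and $e$ is an isomorphism.
\end{proof}

The next proposition is the analogue for $H_2$ of the adjacency statements in \cite[Propositions~6.1 and~7.1]{Bo}.

\begin{proposition}\label{prop:H2}
Assume that $g\geq 5$, or that $g=4$ and $n\geq 2$. Then the map
\[
\sum_\tau(j_\tau)_*\colon\bigoplus_\tau H_2(\cH_\tau)\to H_2(\cH)
\]
is onto, where $\tau$ runs over all transpositions.
\end{proposition}

\begin{proof}
We must show that $E^2_{0,2}=0$. By (i), $E^\infty_{0,2}=0$. The higher differentials arriving at this position start from the positions $(2,1)$ and $(3,0)$. By (ii), $E^2_{3,0}=0$, so it remains to prove that $E^2_{2,1}=0$. Since $E^2_{2,0}=0$, the long exact sequence given by (iii) shows that it suffices to prove that $d^1\colon K_3\to K_2$ is onto.

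By Proposition~\ref{prop:H1}, $K_w=0$ whenever $g(w)\geq 3$. If $g\geq 5$, this gives $K_2=0$, and we are done.

Now let $g=4$ and $n\geq 2$. The only words that contribute to $K_2$ are the words $w=(\tau_1,\tau_2)$ with $g(w)=2$. By Proposition~\ref{prop:lowH1}, $K_w$ is then spanned by $2m_3-3m_2$. Both letters of such a word split, so each of them is supported in a single cycle of $\sigma$.

Choose a transposition $\tau$ that joins two different cycles of $\sigma$, and let $w'=(\tau_1,\tau_2,\tau)$. The cycles of $\tau_1\sigma$, of $\tau_2\sigma$ and of $\tau_2\tau_1\sigma$ refine those of $\sigma$, so $\tau$ merges two cycles of each of these permutations. By \eqref{eq:gw},
\[
g(w')=2,\qquad g(\tau_1,\tau)=g(\tau_2,\tau)=3.
\]
Consider the class $2m_3-3m_2\in K_{w'}$. The inclusion of the stabilizer of a simplex in that of a face sends $m_\nu$ to $m_\nu$, since an interval keeps its type when an arc is forgotten. The resulting class $2m_3-3m_2$ is zero in the two faces of genus three. So the image of our class under $d^1$ spans $K_w$. This holds for each $w$, which proves the surjectivity.
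\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Higher genus case: Picard groups}\label{sec:pic}

\begin{proposition}\label{prop:c1}
For every $\sigma$ and every $g\geq 3$, every line bundle $L$ on $\cH$ satisfies $c_1(L)=0$ in $H^2(\cH,\QQ)$.
\end{proposition}

\begin{proof}
We fix $d$ and use induction on $b$. If $g=3$, or if $g=4$ and $n=1$, we apply Proposition~\ref{prop:lowpic}.

Otherwise, each $\cH_\tau$ parametrizes covers of genus at least three with $b-1$ critical values. By Lemma~\ref{lem:push} and the induction hypothesis, $j_\tau^*c_1(L)=0$ for all $\tau$. By Proposition~\ref{prop:H2}, $c_1(L)$ vanishes on all of $H_2(\cH)$.
\end{proof}

We can now prove the theorems of the introduction.

\begin{proof}[Proof of Theorem~\ref{MT2}]
The first statement is Proposition~\ref{prop:H1}. More precisely, $H^1(\cH)$ is spanned by the winding number of the discriminant of the critical values.

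Let $\overline\cH$ be a smooth projective compactification of $\cH$. The discriminant is a nonconstant invertible function on $\cH$, so it has a zero along some boundary divisor. Its winding number is nonzero on the corresponding meridian, and \eqref{eq:gysin} gives $H^1(\overline\cH)=0$. Therefore $\Pic(\overline\cH)$ embeds in $H^2(\overline\cH,\ZZ)$, and its quotient $\Pic(\cH)$ is finitely generated.

Let $L$ be a line bundle on $\cH$, and let $\overline L$ be an extension to $\overline\cH$. By Proposition~\ref{prop:c1} and \eqref{eq:gysin}, $c_1(\overline L)$ is a rational combination of classes of boundary divisors. So a positive power of $\overline L$ is the bundle of a divisor supported on the boundary, and $L$ is torsion. Hence $\Pic(\cH)$ is finite.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{MT1}]
For $d\leq 5$ this is the main theorem of \cite{DP}, the case $d=2$ being classical. Let $d\geq 6$ and $b=2g-2+2d$. Then $\cH(\mathrm{id},b)$ has trivial rational Picard group, by Theorem~\ref{MT2} if $g\geq 3$ and by Proposition~\ref{prop:lowpic} if $g\leq 2$.

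Let $\cH^\dagger$ be the variety of simply branched covers of degree $d$ and genus $g$ of a fixed $\PP^1$, so that $\cH_{d,g}=[\cH^\dagger/\mathrm{PGL}_2]$. It is a finite \'etale cover of the complement of the discriminant hypersurface in $\mathrm{Sym}^b\PP^1=\PP^b$. Let $W\subset\cH^\dagger$ be the divisor of covers that are branched over $\infty$. It is irreducible, being the image of $\cH(\tau,b-1)$ for a transposition $\tau$. Its class is the pullback of the hyperplane class, which is torsion on the complement of a hypersurface of $\PP^b$. Hence
\[
\Pic(\cH^\dagger)\otimes\QQ=\Pic(\cH^\dagger\setminus W)\otimes\QQ.
\]
Forgetting the numbering is a finite \'etale cover $\cH(\mathrm{id},b)\to\cH^\dagger\setminus W$. Taking norms, we see that the right-hand side vanishes.

Finally, $\mathrm{PGL}_2$ is connected and has no nontrivial character, so a line bundle on $\cH^\dagger$ has at most one linearization \cite[Proposition~1.4]{GIT}. Thus $\Pic(\cH_{d,g})$ embeds in $\Pic(\cH^\dagger)$, and it is torsion.
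\end{proof}

\end{document}
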